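\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newcommand{\proj}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\kk}{\Bbbk}
\newcommand{\kb}{\overline{\Bbbk}}
\newcommand{\Kh}{{\widehat K}}
\newcommand{\Lh}{{\widehat L}}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\J}{\mathcal J}
\newcommand{\W}{\mathcal W}
\newcommand{\Sy}{\mathcal S}
\newcommand{\Ol}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
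\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Ellipticity of complete intersections]{Algebraic ellipticity of complete intersections of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Let $X$ be a smooth algebraic variety over a field $\kk$ of characteristic zero. A {\em spray} on $X$ is a vector bundle $E \to X$ together with a morphism $S\colon E \to X$ which is the identity on the zero section. The spray is {\em dominating} if every restriction $E_x \to X$ is smooth at the origin, and $X$ is called {\em (algebraically) elliptic} if it carries a dominating spray.\\
An elliptic complex variety is unirational, and Gromov asked in \cite[3.5.E$''$]{Gr} whether the converse holds for smooth complete varieties (see also \cite[Section 4]{Za1}).\par
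\medskip
By \cite{Ba} the answer is positive for projective varieties which are rational or, more generally, retract rational. It is positive for smooth cubic hypersurfaces of dimension at least two, by \cite[Theorem 1.1]{KZ2}, and for smooth quartic double spaces, by \cite[Theorem 1.1]{DKZ}; in both cases ellipticity survives the removal of a closed subset of codimension two, as shown in \cite{DKZ}. Further examples, among them the general Gushel--Mukai fourfold, are given in \cite{Za2}. For these special families the sprays come from birational involutions or from quadric fibrations.\par
\medskip
The classical supply of unirational varieties consists of the hypersurfaces and complete intersections whose dimension is large with respect to the degree (\cite{Mo}, \cite{Pr}, \cite{HMP}, \cite{BR}, \cite{Ch}). The results above do not reach them: a very general hypersurface of degree at least four is not retract rational, whatever its dimension, by \cite{Ho} and \cite{BBPZ}, and we know of no published example of an elliptic smooth hypersurface of degree at least four. The holomorphic counterpart of ellipticity, the Oka property, holds for all rationally connected projective manifolds by \cite[Theorem 1.10]{ADGWX}, but this gives no algebraic spray.\par
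\medskip
We answer Gromov's question for complete intersections of every multidegree, provided that the dimension is large enough. No generality assumption is made, and singularities of high codimension are allowed; we set $\dim \emptyset=-1$.

\begin{theorem}\label{main}
Given positive integers $r$ and $d$, there is an integer $N=N(r,d)$ with the following property. Let $X \subset \proj^n_\kk$ be the zero scheme of forms $F_1, \dots, F_r$ of positive degrees at most $d$, let $\Sigma \subset X$ be the locus where their Jacobian matrix has rank less than $r$, and assume that $n-\dim \Sigma \ge N$. Let $Z \subset X$ be a closed subset which contains $\Sigma$ and has dimension at most $n-r-2$. Then $X \setminus Z$ and the punctured affine cone over it are elliptic.\\
In particular, every smooth complete intersection of $r$ hypersurfaces of degree at most $d$ in $\proj^n$, with $n \ge N$, is elliptic.
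\end{theorem}

Since both singular varieties and non closed fields are allowed, the theorem has the following consequences.

\begin{corollary}\label{complex}
Over $\C$ the following varieties are elliptic:
\begin{enumerate}
\item every smooth projective variety of degree $d$ whose dimension is large enough in terms of $d$;
\item the zero locus, in the Grassmannian of $k$-dimensional subspaces of $\C^n$, of any section of $\bigoplus_i S^{\lambda_i}\mathcal U^\ast$ transverse to the zero section, where $\mathcal U$ is the universal subbundle and $n$ is large enough in terms of $k$ and of the partitions $\lambda_i$.
\end{enumerate}
If $X$ is one of these, then every holomorphic map to $X$ from a neighborhood of a compact convex subset of $\C^m$ is a uniform limit, on that subset, of morphisms $\A^m \to X$.
\end{corollary}

\begin{corollary}\label{real}
Let $X \subset \proj^n_\R$ be a smooth complete intersection of $r$ hypersurfaces of degree at most $d$, with $n \ge N(r,d)$. A $\mathcal C^\infty$ map from a nonsingular real algebraic variety to $X(\R)$ can be approximated by regular maps if and only if it is homotopic to a regular map.
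\end{corollary}

Our argument gives no usable value for $N$, and it says nothing about unirational varieties in general.\par
\medskip
The difficulty is one of rationality. A spray requires a rational curve through the generic point of $X$ which is defined over the function field of $X$ itself, while a unirational parametrization gives such a curve only over a finite extension. We treat first the generic complete intersection with a marked point, and then an arbitrary one.\par
\medskip
In the generic case, which occupies sections (3) to (5), we work with forms in infinitely many variables over the field $K$ of their coefficients. We show that a class of systems of equations, built from these forms and their derivatives, can be solved over $K$ as soon as they can be solved over $K((\sigma))$. As in the method of highly tangent lines of \cite{Ch}, we remove one equation of top degree at a time, by taking the residual point of a curve with high order of contact. Lines are not available over $K$, so we use rational normal curves, which we find over $K((\sigma))$ by smoothing a comb with conjugate teeth, an idea due to Koll\'ar \cite{Ko}. The outcome is a rational curve through the marked point, defined over $K$.\par
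\medskip
For an arbitrary $X$ the linear sections through a given point $x$ need not be general. In section (6) we prove that the pull-back of $X$ by a general map $\proj^m \to \proj^n$ of degree $d$ through $x$ is a general pointed complete intersection, for {\em every} $x \in X \setminus \Sigma$. The images of the curves found in the generic case are then put together, in section (7), into a dominating spray.

\section{Background material}

We write $\partial_\nu F$ for the derivative of a polynomial $F$ in the direction of a vector $\nu$, and we call a map a {\em submersion} at a point if its differential at that point is surjective.

\subsection{Sprays}

The following results are needed only for the corollaries. A {\em local spray} on an open subset $U \subset X$ is a morphism $S \colon U \times \A^m \to X$ such that $S(x,0)=x$.

\begin{proposition}\cite[3.5.B]{Gr}, \cite[Theorem 1.1]{KZ1}\label{local}
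A smooth complex variety which is covered by open subsets carrying dominating local sprays is elliptic.
\end{proposition}

\begin{proposition}\cite[Corollary 6.15.2]{Fo}\label{acap}
Let $X$ be an elliptic complex variety. A holomorphic map to $X$ from a neighborhood of a compact convex subset of $\C^m$ can be approximated, uniformly on that subset, by morphisms $\A^m \to X$.
\end{proposition}

A nonsingular real algebraic variety is {\em malleable} if it has a dominating spray in the category of real algebraic varieties and regular maps.

\begin{proposition}\cite[Section 4]{BK}\label{mall}
A $\mathcal C^\infty$ map from a nonsingular real algebraic variety to a malleable one can be approximated by regular maps in the $\mathcal C^\infty$ topology if and only if it is homotopic to a regular map.
\end{proposition}

\subsection{Polynomial maps over Laurent series}

Let $K$ be a field, let $\Kh=K((\sigma))$, with the $\sigma$-adic topology, and let $V$ be a $K$-vector space of infinite dimension. For an extension $K'$ of $K$ we set $V_{K'}=V \otimes_K K'$; thus every element of $V_\Kh$ lies in $W((\sigma))$ for some finite dimensional $W \subset V$. A function is called {\em polynomial} if its restrictions to finite dimensional subspaces are polynomial. If $U \subset V$ is a subspace and $v_i \in V_{K'}$, expressions such as ``$v_1 \notin U$'' and ``independent modulo $U$'' refer to $U_{K'}$.

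\begin{lemma}\label{ift}
Let $\Phi \colon \Kh^b \times V_\Kh^m \to \Kh^s$ be a polynomial map. Assume that $\Phi(\beta,v)=0$ and that $\Phi(\beta, \cdot)$ is a submersion at $v$.
\begin{itemize}
\item[(a)] There are a finite dimensional $W \subset V$ and a continuous map $\beta' \mapsto v(\beta') \in W_\Kh^m$, defined near $\beta$, such that $v(\beta)=v$, $\Phi(\beta',v(\beta'))=0$ and $\Phi(\beta',\cdot)$ is a submersion at $v(\beta')$.
\item[(b)] For every finite dimensional $U \subset V$ there is $v' \in V_\Kh^m$, whose components are independent modulo $U$, such that $\Phi(\beta,v')=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $W$ so large that $v \in W_\Kh^m$ and the restriction of $\Phi(\beta,\cdot)$ to $W_\Kh^m$ is a submersion at $v$. Then (a) is the implicit function theorem over a complete valued field.\\
For (b) assume also that $U \subset W$, and choose $u \in V^m$ with components independent modulo $W$. The same theorem, applied to $(\lambda,w) \mapsto \Phi(\beta,w+\lambda u)$ on $\Kh \times W_\Kh^m$, gives a zero $v'=w+\lambda u$ with $\lambda \neq 0$.
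\end{proof}

\subsection{Forms with small singular locus}

The next estimate is of a familiar kind in the theory of forms of high rank (cf. \cite{KaZi}); the restriction to the diagonal in its proof is due to Birch \cite{Bi}.

\begin{lemma}\label{birch}
Let $F_1, \dots, F_r$ be forms on $\kb^{\,n+1}$ of positive degrees $d_i \le d$, let $\Sigma$ be as in Theorem $(\ref{main})$, and assume that $n - \dim \Sigma \ge N>r$. Let $a \ge 1$, set $\beta=\binom{a+d-1}{a}$, and let $D \subset (\A^{n+1})^a$ be the set of $(w_1, \dots, w_a)$ such that the linear map
$$\kb^{\,n+1} \longrightarrow \bigoplus_i \kb[u_1, \dots, u_a]_{d_i-1}, \qquad \nu \longmapsto \Big((\partial_\nu F_i)\big(\textstyle\sum u_lw_l\big)\Big)_i$$
is not surjective. Then $D$ has codimension at least $N-r-r\beta$.
\end{lemma}

\begin{proof}
Let $G$ be a non-trivial linear combination of forms $F_i$ of the same degree. The set $\{\nabla G=0\}$ is either empty or a cone, and its intersection with $\{F_1=\dots=F_r=0\}$ lies in the cone over $\Sigma$. Hence it has codimension at least $N-r$.\\
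Write $[u^\alpha]$ for the coefficient of $u^\alpha$. The set $D$ is the union of the sets
$$D_\theta=\Big\{ \sum_{i}\sum_{|\alpha|=d_i-1} \theta_{i,\alpha}\,[u^\alpha]\,(\nabla F_i)\big({\textstyle\sum u_lw_l}\big)=0\Big\},$$
where $\theta=(\theta_{i,\alpha}) \neq 0$ varies in a space of dimension at most $r\beta$. So it is enough to show that each $D_\theta$ has codimension at least $N-r$.\\
The terms with index $\alpha$ have multidegree $\alpha$ in $(w_1, \dots, w_a)$. Give the $w_l$ positive integral weights for which the multi-indices with $|\alpha|<d$ have distinct weights. Let $\alpha$ be the heaviest one for which some $\theta_{i,\alpha}$ is not zero, and set $G=\sum_i\theta_{i,\alpha}F_i$. Replacing equations by their initial forms does not lower the dimension of the zero set, so $\dim D_\theta$ is at most the dimension of $\{[u^\alpha](\nabla G)(\sum u_lw_l)=0\}$. This set is either empty or a cone, and it meets the diagonal $w_1= \dots=w_a$ in $\{\nabla G=0\}$, because the characteristic is zero. Therefore its codimension is at least $N-r$.
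\end{proof}

\section{Generic forms in infinitely many variables}

In this section and in the next two we fix positive integers $d_1, \dots, d_r$ and we study the generic forms of these degrees which vanish at a given point.\par
\medskip
Let $z_0,z_1, \dots$ be countably many variables. For every $i$ and every monomial $z^\alpha \neq z_0^{d_i}$ of degree $d_i$ take an indeterminate $a_{i,\alpha}$, and let $K=\Q(a_{i,\alpha})$. Let $V$ be the $K$-vector space with basis $e_0,e_1, \dots$ and coordinates $z_0,z_1, \dots$, and set $V_n=\langle e_0, \dots, e_n\rangle$. The sums $f_i=\sum_\alpha a_{i,\alpha}z^\alpha$ are polynomial functions on $V$, and $f=(f_1, \dots, f_r)$ vanishes at $e_0$.\\
Given an extension $K'$ of $K$ and a finite dimensional subspace $U \subset V_{K'}$, denote by $\E(U,m)$ the affine space of $r$-tuples of forms of degrees $d_1, \dots, d_r$ on $U \oplus (K')^m$ which restrict to $f$ on $U$. Define
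$$\Pi \colon V_{K'}^m \longrightarrow \E(U,m), \qquad \Pi(v_1, \dots, v_m)(y,u)=f\big(y+\textstyle\sum u_kv_k\big).$$
Part (b) of the next lemma is the extension property of the homogeneous tensor spaces of \cite{HS}.

\begin{lemma}\label{generic}
With the notation above:
\begin{itemize}
\item[(a)] $\Pi$ is a submersion at every $m$-tuple which is independent modulo $U$;
\item[(b)] if $K'$ is algebraically closed, then every point of $\E(U,m)$ is the image of an $m$-tuple which is independent modulo $U$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Choose $n$ such that $(V_n)_{K'}$ contains $W=U \oplus \langle v_1, \dots, v_m\rangle$. The tuples $((\partial_{e_l}f_i)|_{V_n})_i$, for $l>n$, have distinct indeterminates as their coefficients, so they span $\bigoplus_i S^{d_i-1}V_n^\ast$. Hence $\nu \mapsto ((\partial_\nu f_i)|_W)_i$ maps $V_{K'}$ onto $\bigoplus_i S^{d_i-1}W^\ast$. The differential of $\Pi$ sends $(\nu_1, \dots, \nu_m)$ to $\sum_k u_k(\partial_{\nu_k}f)|_W$, so its image consists of all the tuples of forms which vanish on $U$.\par
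\smallskip
(b) Adding one vector at a time we reduce to $m=1$. If $U \subset (V_n)_{K'}$, every element of $\E(U,1)$ is the restriction of an element of $\E((V_n)_{K'},1)$, so we can assume that $U=(V_n)_{K'}$. Let $s=\dim \E(U,1)$ and $W=\langle e_{n+1}, \dots, e_{n+s+1}\rangle$. The coordinates of $\Pi|_W$ are $s$ forms of positive degree whose coefficients are distinct indeterminates. Together with $z_{n+s+1}$ they have no common zero other than the origin, so they define a finite surjective morphism $W \to \A^{s+1}$. Thus every value is taken by $\Pi$ at a vector with $z_{n+s+1}=1$.
\end{proof}

\begin{definition}
Let $U \subset V$ be a finite dimensional subspace. We denote by $\D(U)$ the graded $K$-vector space spanned by the forms $\partial_{y_1}\cdots\partial_{y_k}f_i$, with $y_1, \dots, y_k \in U$ and $0 \le k<d_i$. An {\em adapted basis} of $\D(U)$ is a basis $g_1, \dots, g_s$ consisting of forms whose degrees $j_1 \le \dots \le j_s$ do not decrease.
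\end{definition}

By Taylor's formula, if $U \subset U'$ and $y \in U'$, then, as a function of $v$,
\begin{equation}\label{taylor}
g_l(y+v)-g_l(v) \ \text{ belongs to } K \oplus \D(U') \text{ and has degree less than } j_l;
\end{equation}
moreover it depends polynomially on $y$.\\
The coefficients of the $f_i(y+v)-f_i(y)$, as polynomials in $y \in U$, span $\D(U)$, and they are linearly independent by Lemma (\ref{generic}) with $m=1$. It follows that an adapted basis identifies $\E(U,m)$ with the space of {\em all} $s$-tuples of forms of degrees $j_1, \dots, j_s$ in $u_1, \dots, u_m$, in such a way that
\begin{equation}\label{dict}
\Pi(v_1, \dots, v_m)=\big(g_l(\textstyle\sum u_kv_k)\big)_{l}.
\end{equation}

\begin{lemma}\label{curves}
Let $g_1, \dots, g_s$ be an adapted basis of $\D(U)$, and let $p(t)=p_0+p_1t+\dots+p_\delta t^\delta$, where the $p_k \in V_{K'}$ are independent modulo $U$.
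\begin{itemize}
\item[(a)] The coefficients of $1,t, \dots, t^{(j_l-1)\delta}$ in $g_l(p(t))$, for $l=1, \dots, s$, seen as functions of $p_0$ alone, define a submersion at $p_0$. In particular $g=(g_1, \dots, g_s)$ is a submersion at every vector outside $U$.
\item[(b)] The coefficients of $t, \dots, t^{j_l\delta}$ in $g_l(p(t))$, for $l=1, \dots, s$, seen as functions of $(p_1, \dots, p_\delta)$, define a submersion at $(p_1, \dots, p_\delta)$.
\end{itemize}
\end{lemma}

\begin{proof}
Set $G_l=g_l(u_0p_0+\dots+u_\delta p_\delta)$. By Lemma (\ref{generic}.a), applied to $U\oplus\langle p_1, \dots, p_\delta\rangle$, and by (\ref{dict}), a first order variation of $p_0$ changes the $G_l$ by arbitrary forms of degree $j_l$ divisible by $u_0$. Setting $u_k=t^k$, these give all the polynomials of degree at most $(j_l-1)\delta$. This proves (a), whose last assertion is the case $\delta=0$.\\
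In the same way, a variation of $(p_1, \dots, p_\delta)$ changes the $G_l$ by arbitrary forms not containing the monomial $u_0^{j_l}$, and these give all the polynomials of degree at most $j_l\delta$ without constant term.
\end{proof}

\section{A family of osculating curves}

Here we construct the curves on which the induction of the next section is based. Throughout the section we fix a finite dimensional $U \subset V$, an adapted basis $g_1, \dots, g_s$ of $\D(U)$, a vector $x \in V \setminus U$, polynomials $c_1, \dots, c_s \in K[\eps]$ such that $c_l(0)=g_l(x)$, and an integer $\kappa \ge 2$ not smaller than their degrees.\\
The first lemma gives a rational curve through $(0,x)$, defined over $\Kh$, on the variety $g(v)=c(\eps)$. It is an explicit version of the comb construction of \cite{Ko}.

\begin{lemma}\label{comb}
There exist a monic non-constant $P \in K[t]$, a non-zero $\hat \eta \in \Kh$ and a polynomial $\hat p \in V_\Kh[t]$ of degree $\delta=\kappa\deg P$, with leading coefficient $x$ and with its $\delta+1$ coefficients independent modulo $U$, such that
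$$g_l(\hat p)=P^{\kappa j_l}\,c_l(\hat\eta P'/P), \qquad l=1, \dots, s.$$
\end{lemma}

\begin{proof}
Write $c_l=\sum_{k=0}^\kappa c_{l,k}\eps^k$. By Lemma (\ref{generic}.b), applied to $U \oplus \langle x \rangle$ over $\overline K$, and by (\ref{dict}), there are $\tau_1, \dots, \tau_\kappa \in V_{\overline K}$, independent modulo $U \oplus \langle x\rangle$, such that
$$g_l(u_0x+u_1\tau_1+\dots+u_\kappa\tau_\kappa)=u_0^{j_l-1}\sum_{k=0}^\kappa c_{l,k}u_k.$$
In particular
\begin{equation}\label{tooth}
g_l(x+u\tau_1+\dots+u^\kappa\tau_\kappa)=c_l(u).
\end{equation}
The $\tau_k$ are defined over a finite extension $L=K(\theta_1)$. Let $P$ be the minimal polynomial of $\theta_1$ and let $\theta_1, \dots, \theta_\mu$ be its roots. Since $\Lh=L \otimes_K \Kh=L((\sigma))$ is a field, $P$ is irreducible over $\Kh$.\par
\medskip
Take as unknowns $\eta \in \Kh$ and a tuple $v$ of vectors $v_{k,h} \in V_\Kh$, with $1 \le k \le \kappa$ and $0 \le h<\mu$. Set $v_k^{(i)}=\sum_h\theta_i^hv_{k,h}$; the map $v \mapsto (v_k^{(1)})_k$ identifies $V_\Kh^{\kappa\mu}$ with $V_\Lh^\kappa$. The rational functions
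$$\gamma(t)=x+\sum_{i=1}^\mu\sum_{k=1}^\kappa\Big(\frac{\eta}{t-\theta_i}\Big)^kv_k^{(i)}, \qquad
\Delta_l(t)=g_l(\gamma(t))-c_l\Big(\sum_{i=1}^\mu\frac{\eta}{t-\theta_i}\Big)$$
are defined over $\Kh$, and $\Delta_l(\infty)=g_l(x)-c_l(0)=0$.\\
Substitute $t=\theta_1+\eta/u$. Then $\eta/(t-\theta_1)=u$, while for $i \neq 1$
$$\frac{\eta}{t-\theta_i}=\frac{\eta}{\theta_1-\theta_i+\eta u^{-1}} \in \eta\,\overline K[\eta][[u^{-1}]].$$
Hence $\Delta_l$ becomes a Laurent series in $u^{-1}$ with no power of $u$ above $u^{j_l\kappa}$. Its coefficients are polynomials in $(\eta,v)$, defined over $L$ by Galois invariance. Let $\Phi(\eta,v)$ be the collection of the coefficients of $u, \dots, u^{j_l\kappa}$, for all $l$.\\
For $\eta=0$ these are the coefficients of $g_l(x+\sum_k u^kv_k^{(1)})-c_l(u)$. So, at the point given by $v_k^{(1)}=\tau_k$, the map $\Phi(0,\cdot)$ vanishes, by (\ref{tooth}), and is a submersion, by Lemma (\ref{curves}.b). Applying in turn the two parts of Lemma (\ref{ift}) we find $\hat \eta \neq 0$ and a tuple $v$, independent modulo $U \oplus \langle x\rangle$, such that $\Phi(\hat\eta,v)=0$.\par
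\medskip
For this choice $\Delta_l$ has no pole at $\theta_1$, hence it has no pole at any root of $P$; since it vanishes at infinity, it is zero. So $\hat p=P^\kappa\gamma$ satisfies the equations of the statement, and its leading term is $xt^\delta$. Finally, the polynomials $P^\kappa$ and $P^\kappa/(t-\theta_i)^k$ are a basis of the polynomials of degree at most $\delta$. Therefore the coefficients of $\hat p$ span the same space as $x$ and the $v_k^{(i)}$, that is, as $x$ and the $v_{k,h}$.
\end{proof}

We do not know how to make this curve rational over $K$ directly. However, once its constant term is dropped, it belongs to a family which is parametrized by an open subset of an affine space over $K$.

\begin{proposition}\label{gc}
Let $P$ and $\delta$ be as in Lemma $(\ref{comb})$. There exist a finite dimensional subspace $U' \subset V$ containing $U$, an open subset $\J$ of an affine space over $K$, an invertible function $\eta$ on $\J$, and polynomials
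$$J_b(t)=xt^\delta+p_{\delta-1}(b)t^{\delta-1}+\dots+p_1(b)t,$$
with coefficients in $U'$ depending regularly on $b \in \J$ and with $p_{\delta-1}(b) \notin \langle x\rangle$, such that
\begin{equation}\label{res}
g_l(J_b(t)+v)-P^{\kappa j_l}\,c_l(\eta(b)P'/P)=\sum_{k=0}^{(j_l-1)\delta}\Lambda_{l,k}(b,v)\,t^k
\end{equation}
for all $l$, where the $\Lambda_{l,k} \in \Ol(\J)\otimes(K \oplus \D(U'))$ have the following properties:
\begin{itemize}
\item[(a)] $\Lambda_{l,0}-g_l$ and the $\Lambda_{l,k}$ with $k \ge 1$ have degree less than $j_l$ in $v$;
\item[(b)] for every $b$ the functions $\Lambda_{l,k}(b,\cdot)$ are linearly independent modulo constants;
\item[(c)] the $\Lambda_{l,k}$ have a common zero $(\hat b,\hat v)$, with $\hat b \in \J(\Kh)$ and $\hat v \in V_\Kh$, $\hat v \notin U'$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\hat \eta$ and $\hat p=\sum \hat p_kt^k$ be given by Lemma (\ref{comb}). Choose $U' \supset U$ such that $U'_\Kh$ contains the $\hat p_k$ and $dg(x)\colon U' \to K^s$ is onto, which is possible by Lemma (\ref{curves}.a). Write $U'=U_0 \oplus U_1$, where $U_0$ is the kernel of $dg(x)$.\\
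For $b=(\eta,p_1, \dots, p_{\delta-1}) \in \A^1 \times (U')^{\delta-1}$ the left hand side of (\ref{res}) is a polynomial in $t$ of degree at most $j_l\delta$, because $\deg c_l \le \kappa$. The vector $v$ occurs only in its terms of degree at most $(j_l-1)\delta$. The coefficient of $t^{j_l\delta}$ is $g_l(x)-c_l(0)=0$ and, for $1 \le k \le \delta-1$, the coefficient of $t^{j_l\delta-k}$ is
$$dg_l(x)(p_{\delta-k})+\text{a polynomial in }\eta,\ p_{\delta-1}, \dots, p_{\delta-k+1}.$$
The vanishing of these coefficients for all $l$ determines successively the components in $U_1$ of $p_{\delta-1}, \dots, p_1$. So it defines a variety $\J_0 \simeq \A^1 \times U_0^{\delta-1}$. On $\J_0$ we have (\ref{res}), and (a) follows from (\ref{taylor}), since $J_b$ is divisible by $t$.\par
\medskip
The point $\hat b=(\hat\eta,\hat p_1, \dots, \hat p_{\delta-1})$ lies in $\J_0(\Kh)$, and all the $\Lambda_{l,k}$ vanish at $(\hat b,\hat p_0)$. By Lemma (\ref{curves}.a) the functions $\Lambda_{l,k}(\hat b,\cdot)$ define a submersion at $\hat p_0$; in particular they are independent modulo constants. Recall also that $\delta \ge 2$. Thus the open subset $\J \subset \J_0$ on which $\eta \neq 0$, $p_{\delta-1} \notin \langle x\rangle$ and (b) holds contains $\hat b$. Finally, Lemma (\ref{ift}.b) allows us to replace $\hat p_0$ with a vector $\hat v \notin U'$.
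\end{proof}

\section{The generic complete intersection - Rational curves}

The goal of this section is a rational curve through $e_0$, defined over $K$, on which $f$ vanishes. We will deduce it from a statement on a larger class of equations, which is suited to induction.

\begin{definition}
A {\em system} consists of a finite dimensional $U \subset V$, an adapted basis $g_1, \dots, g_s$ of $\D(U)$, an integer $1 \le a \le s$, a non-empty open subset $B$ of an affine space over $K$ and regular functions $c_1, \dots, c_a$ on $B$. Its equations are
$$g_l(v)=c_l(b), \qquad l=1, \dots, a.$$
A {\em rational solution} is a solution with $b \in B(K)$ and $v \in V$. A {\em formal solution} is a solution with $b \in B(\Kh)$ and $v \in V_\Kh$, $v \notin U$.\\
The {\em type} of the system is the pair $(j,h)$, where $j=j_a$ is the top degree of its equations and $h$ is the number of its equations of that degree. Types are ordered lexicographically.
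\end{definition}

\begin{remark}\label{sub}
In the setting of Proposition (\ref{gc}) let $I$ be a set of pairs $(l,k)$, and let $g'_1, \dots, g'_{s'}$ be an adapted basis of $\D(U')$ such that the $\Lambda_{l,k}$ with $(l,k) \in I$ are combinations of $1,g'_1, \dots, g'_{a'}$. Then the equations $\Lambda_{l,k}=0$, $(l,k) \in I$, can be written as a system $\Sy_I$ with left hand sides $g'_1, \dots, g'_{a'}$, and $\Sy_I$ has a formal solution.\\
Indeed, replace each $g'_i$ with a variable $\xi_i$, so that the $\Lambda_{l,k}$ become functions on $\J \times \A^{s'}$, affine linear in $\xi$. By Proposition (\ref{gc}.b), after shrinking $\J$ to the locus where a suitable minor, not zero at $\hat b$, is invertible, those indexed by $I$ cut out in $\J \times \A^{a'}$ a variety $B' \simeq \J \times \A^{a'-|I|}$. The system $\Sy_I$ is $g'_i(v)=\xi_i$, $i \le a'$, with parameter $(b,\xi) \in B'$; a formal solution is given by Proposition (\ref{gc}.c).
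\end{remark}

\begin{theorem}\label{solve}
If a system has a formal solution, then the points
$$(b,g_{a+1}(v), \dots, g_s(v)),$$
where $(b,v)$ runs over its rational solutions, are Zariski dense in $B \times \A^{s-a}$.
\end{theorem}

\begin{proof}
Let $(\hat b,\hat v)$ be a formal solution. We argue by induction on the type $(j,h)$.\\
If $j=1$, choose a finite dimensional $W \subset V$ such that $\hat v \in W_\Kh$ and $g|_W \colon W \to \A^s$ is smooth at $\hat v$. As $g_1, \dots, g_a$ are independent linear forms on $W$, the solutions in $B \times W$ form the product of $B$ with an affine space, in which $K$-points are dense. The map from this product to $B \times \A^{s-a}$ is a base change of $g|_W$, so it is smooth at $(\hat b,\hat v)$, hence dominant.\\
From now on $j \ge 2$. The first two steps do not change the type.\par
\medskip
{\em Step 1. We can assume that $B \subset \A^1$, with coordinate $\eps$, and that $\hat b=\sigma$.}\\
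Let $H$ be a non-zero polynomial on $B \times \A^{s-a}$; we need a rational solution at which $H$ does not vanish. By Lemma (\ref{curves}.a) and Lemma (\ref{ift}.a), every point of $B(\Kh)$ close to $\hat b$ is part of a formal solution. Laurent polynomials are dense in $\Kh$, and a non-zero polynomial does not vanish on a non-empty $\sigma$-adic open set. So we can choose such a point $b(\sigma)$ with coordinates in $K[\sigma,\sigma^{-1}]$ and with $H(b(\sigma),\cdot) \neq 0$. It is then enough to prove the theorem for the system $g_l(v)=c_l(b(\eps))$, defined on $\{\eps \neq 0 \mid b(\eps) \in B\}$.\par
\medskip
{\em Step 2. We can assume that $B=\A^1$ and that $c_l(0)=g_l(x)$, for $l \le a$, where $x \in V \setminus U$.}\\
Consider a substitution $v=y(\eps)+\lambda(\eps)v'$, with $y \in U \otimes K(\eps)$ and $\lambda \in K(\eps)^\ast$. By (\ref{taylor}), $g_l(v)$ is the sum of $\lambda^{j_l}g_l(v')$ and of a linear combination, over $K(\eps)$, of $1$ and of the $g_i(v')$ with $j_i<j_l$. Since the basis is adapted, away from finitely many values of $\eps$ the system is transformed into a system $g_l(v')=c'_l(\eps)$, $l \le a$, and the points in the statement undergo a birational transformation of $\A^1 \times \A^{s-a}$. So the conclusions for the two systems are equivalent.\\
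Let $x$ be the first coefficient of the Laurent series $\hat v$ which is not in $U$, and write $\hat v=y(\sigma)+\sigma^Mv_1$, where $y$ is a Laurent polynomial with coefficients in $U$ and $v_1$ is a power series with constant term $x$. With this $y$ and with $\lambda=\eps^M$ we get $c'_l(\sigma)=g_l(v_1)$, so the $c'_l$ are regular at $0$, with value $g_l(x)$. Let $Q$ be a common denominator for them, with $Q(0)=1$. Taking instead $\lambda=\eps^M/Q$, the right hand sides become the polynomials $Q^{j_l}c'_l$, as required.\par
\medskip
{\em Step 3. Removing one equation of top degree.}\\
Set $c_l=g_l(x)$ for $l>a$ and apply Proposition (\ref{gc}). Since $j_a \ge 2$, both $\Lambda_{a,0}$ and $\Lambda_{a,1}$ occur in (\ref{res}). Let
$$I=\{(l,k) \mid l \le a,\ 0 \le k \le (j_l-1)\delta\}\setminus\{(a,0),(a,1)\}.$$
Choose an adapted basis of $\D(U')$ whose first $a'$ elements are a basis of the part of degree less than $j$, followed by the $h-1$ forms $g_l$ with $l<a$ and $j_l=j$. By Proposition (\ref{gc}.a), the $\Lambda_{l,k}$ with $(l,k) \in I$ are combinations of $1$ and of these $a'$ forms. Hence Remark (\ref{sub}) gives a system $\Sy_I$, with a formal solution, whose type is smaller than $(j,h)$. By induction its rational solutions $(b,v)$ give a dense set of points $(b,g'(v))$ of the irreducible variety
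$$Y=B' \times \A^{s'-a'}=\{(b,\xi) \in \J \times \A^{s'} \mid \Lambda_{l,k}=0 \text{ for } (l,k) \in I\}.$$
By Proposition (\ref{gc}.b), on every fiber of $Y \to \J$ the functions $\Lambda_{l,k}$ with $(l,k) \notin I$ are part of a system of affine coordinates. So we can define rational functions on $Y$ by
$$t_\ast=-\frac{\Lambda_{a,0}}{\Lambda_{a,1}}, \qquad \eps_\ast=\eta\,\frac{P'(t_\ast)}{P(t_\ast)}, \qquad
\rho_l=c_l(\eps_\ast)+P(t_\ast)^{-\kappa j_l}\sum_k\Lambda_{l,k}\,t_\ast^k.$$
For $l \le a$ we have $\rho_l=c_l(\eps_\ast)$, by the definitions of $Y$ and of $t_\ast$. Moreover the map $(\eps_\ast,\rho_{a+1}, \dots, \rho_s)\colon Y \dashrightarrow \A^1 \times \A^{s-a}$ is dominant. In fact, on a fiber of $Y \to \J$, the function $\eps_\ast$ is not constant and depends only on $\Lambda_{a,0}$ and $\Lambda_{a,1}$, while each $\rho_l$ with $l>a$ can be given any value by varying $\Lambda_{l,0}$ alone.\\
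Now let $(b,v)$ be a rational solution of $\Sy_I$ with $\Lambda_{a,1} \neq 0$ and $P(t_\ast) \neq 0$, and set
$$v_\ast=P(t_\ast)^{-\kappa}(J_b(t_\ast)+v) \in V.$$
By (\ref{res}) we have $g_l(v_\ast)=\rho_l$ for every $l$. Therefore $(\eps_\ast,v_\ast)$ is a rational solution of the given system, and the solutions obtained in this way give a dense subset of $\A^1 \times \A^{s-a}$.
\end{proof}

\begin{corollary}\label{universal}
Given $d_1, \dots, d_r$ there is an integer $m \ge 1$ with the following property. Let $\F$ be the affine space over $\Q$ of the $r$-tuples of forms of degrees $d_1, \dots, d_r$ in $z_0, \dots, z_m$ which vanish at $e_0$. There are a dense open subset $\Omega \subset \F$ and an $(m+1)$-tuple $\gamma_\phi(t_0,t_1)$ of binary forms of the same degree, whose coefficients are regular functions of $\phi \in \Omega$, such that, for every geometric point $\phi$ of $\Omega$:
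\begin{itemize}
\item[(a)] the components of $\gamma_\phi$ have no common zero on $\proj^1$, and $\phi \circ \gamma_\phi=0$;
\item[(b)] writing $\gamma_\phi(t)=\gamma_\phi(1,t)$, we have $\gamma_\phi(0)=e_0$ and $\gamma_\phi'(0) \notin \langle e_0\rangle$.
\end{itemize}
\end{corollary}

\begin{proof}
Apply Proposition (\ref{gc}) with $U=0$, so that $\D(U)$ is spanned by the $f_i$, with $x=e_0$ and with all $c_l=0$. In Remark (\ref{sub}) take as $I$ the set of all pairs, and $a'=s'$. By Theorem (\ref{solve}) the system $\Sy_I$ has a rational solution $(b,v)$; then $p=J_b+v \in V[t]$ satisfies $f(p)=0$. The polynomial $t^\delta p(1/t)$ begins with $e_0+p_{\delta-1}(b)t$. Dividing it by the greatest common divisor of its components, normalized to have value $1$ at $t=0$, and homogenizing, we get a tuple $\gamma$ over $K$ which satisfies (a) and (b) for $f$. It takes values in some $V_m$.\\
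The coefficients of $\gamma$ are rational functions of the coefficients of $f|_{V_m}$ and of finitely many other indeterminates, that is, rational functions on some $\F \times \A^q$. On a dense open subset they are regular and (a) and (b) hold. It is now enough to restrict them to $\F \times \{y\}$, for a general $y \in \Q^q$.
\end{proof}

\section{Arbitrary complete intersections - Pull-backs}

We return to the setting of Theorem (\ref{main}) and transfer the curves of Corollary (\ref{universal}) to $X$. It is natural to try with linear sections, since a form with small singular locus restricts to the general form in few variables (cf. \cite{HMP}, \cite{KaZi}). This fails when the sections are required to pass through a given point.

\begin{example}
Let $X$ be the Fermat hypersurface of degree $d \ge 3$ and let $x=(1,\omega,0, \dots, 0)$, with $\omega^d=-1$. The intersection of $X$ with its tangent hyperplane at $x$ is a cone with vertex $x$. The same is true for every linear section of $X$ which is smooth at $x$, however large the dimension of $X$ is. So these sections, when their dimension is positive, are never general pointed hypersurfaces.
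\end{example}

We will use maps of degree $d$ instead of linear maps. We can assume that $d \ge 2$; set $d_i=\deg F_i$ and let $m$, $\F$, $\Omega$ and $\gamma_\phi$ be given by Corollary (\ref{universal}) for the degrees $dd_1, \dots, dd_r$. Set
$$a=\binom{m+d}{d}-1, \qquad \beta=\binom{a+d-1}{a}.$$
We define $N(r,d)$ as the maximum of $(r^2+r)\beta+r+1$ over the finitely many choices of $d_1, \dots, d_r \le d$.\par
\medskip
Let $C \subset \A^{n+1}$ be the zero scheme of $F=(F_1, \dots, F_r)$, let $\widehat Z \subset C$ be the cone over $Z$, vertex included, and set $C^\circ=C \setminus \widehat Z$. Then $C^\circ$ is smooth of dimension $n+1-r$, and $\dim \widehat Z \le n-1-r$.\\
In the rest of this section we work over $\kb$. Let $R=\kb[z_0, \dots, z_m]$ and let $\m=(z_1, \dots, z_m)$ be the ideal of $[e_0]$, so that $\dim \m_d=a$ and $\F=\bigoplus_i\m_{dd_i}$. Let $\W=\kb^{\,n+1}\otimes\m_d$; this is an affine space defined over $\kk$. For $x \in C$ and $w \in \W$ set
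$$q_{x,w}(z)=z_0^d\,x+w(z), \qquad \Psi_x(w)=F \circ q_{x,w} \in \F.$$

\begin{lemma}\label{onto}
Let $x \in C^\circ$. For general $w \in \W$ the map
\begin{equation}\label{star}
\kb^{\,n+1}\otimes R_{d-2} \longrightarrow \bigoplus_i R_{dd_i-2}, \qquad \nu \otimes h \longmapsto \big(h\cdot(\partial_\nu F_i)(q_{x,w})\big)_i
\end{equation}
is surjective.
\end{lemma}

\begin{proof}
The condition is open, so it is enough to find one $w$. Choose $\nu_1, \dots, \nu_r$ such that $((\partial_{\nu_k}F_i)(x))_{i,k}$ is the identity matrix, and consider the $(w_1, \dots, w_a) \in (\A^{n+1})^a$ such that, identically in $u_0, \dots, u_a$,
\begin{equation}\label{flat}
(\partial_{\nu_k}F_i)(u_0x+u_1w_1+\dots+u_aw_a)=u_0^{d_i-1}(\partial_{\nu_k}F_i)(x) \qquad \text{for all } i,k.
\end{equation}
They form a cone defined by at most $r^2\beta$ homogeneous equations of positive degree. Since $N-r-r\beta>r^2\beta$, this cone has a point $(w_1, \dots, w_a)$ outside the set $D$ of Lemma (\ref{birch}).\\
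Let $h_1, \dots, h_a$ be the monomials of $\m_d$ and set $w=\sum h_lw_l$. For $\lambda \in \kb$ denote by $M_\lambda$ the image of the map obtained from (\ref{star}) by replacing $q_{x,w}$ with $\lambda z_0^dx+w$. We call {\em order} of a monomial its degree in $z_1, \dots, z_m$.\par
\medskip
If $\lambda \neq 0$ then, by (\ref{flat}), $M_\lambda$ contains $A=\bigoplus_i z_0^{d(d_i-1)}R_{d-2}$, whose summands are spanned by the monomials of order at most $d-2$.\\
Since $(w_1, \dots, w_a) \notin D$, we have $M_0=\bigoplus_i(\m_d)^{d_i-1}R_{d-2}$. The $i$-th summand contains every monomial of degree $dd_i-2$ and of order at least $d_i-1$, because such a monomial is a product of $d_i-1$ monomials of $\m_d$ and of one of degree $d-2$.\\
As $d_i \le d$, the sum $A+M_0$ is the whole target. Hence the same holds for $A+M_\lambda=M_\lambda$, for general $\lambda \neq 0$. Finally $\lambda z_0^dx+w=\lambda q_{x,w/\lambda}$, and the factor $\lambda$ only rescales the summands of the target; so $w/\lambda$ is as required.
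\end{proof}

Call a pair $(x,w) \in C^\circ \times \W$ {\em admissible} if $\phi=\Psi_x(w)$ belongs to $\Omega$ and $q_{x,w}(\gamma_\phi(t_0,t_1)) \notin \widehat Z$ for every $[t_0:t_1] \in \proj^1$. Since $\proj^1$ is proper, the admissible pairs form an open subset, defined over $\kk$. For such a pair
$$s_w(x,t)=q_{x,w}(\gamma_\phi(t))$$
is a polynomial in $t$, with coefficients regular in $(x,w)$; it takes values in $C^\circ$, and $s_w(x,0)=x$. We call $\partial_ts_w(x,0) \in T_xC$ the {\em velocity} of the pair.

\begin{proposition}\label{adm}
Let $x \in C^\circ(\kb)$. The velocities of the admissible pairs $(x,w)$, with $w \in \W(\kk)$, span $T_xC$.
\end{proposition}

\begin{proof}
Fix a hyperplane $L \subset T_xC$. The $w \in \W$ such that $(x,w)$ is admissible, with velocity outside $L$, form an open subset. Since $\W(\kk)$ is dense in $\W$, it is enough to show that this subset is not empty.\par
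\medskip
Assume that (\ref{star}) is onto for $w$, and let $\zeta \subset \proj^m$ be a subscheme of length one or two containing $[e_0]$. Its ideal $I_\zeta$ is generated in degree at most two. So, multiplying (\ref{star}) by $(I_\zeta)_2$, we see that
\begin{equation}\label{zeta}
d\Psi_x(w)\colon \kb^{\,n+1}\otimes(I_\zeta)_d \longrightarrow \bigoplus_i(I_\zeta)_{dd_i}
\end{equation}
is onto. For $\zeta=[e_0]$ this says that $\Psi_x$ is smooth at $w$. Hence, by Lemma (\ref{onto}), the set $\W^\circ$ of the $w \in \Psi_x^{-1}(\Omega)$ for which (\ref{star}) is onto is open and not empty. Let $T$ be a connected component of a non-empty fiber $\W^\circ \cap \Psi_x^{-1}(\phi)$; it is smooth, with tangent spaces $\ker d\Psi_x(w)$.\\
By (\ref{zeta}), if $w \in T$ and $d\Psi_x(w)$ sends an element $\nu\otimes h \in \W$ into $\bigoplus_i(I_\zeta)_{dd_i}$, then $\nu \otimes h$ is congruent modulo $I_\zeta$ to a tangent vector to $T$ at $w$. We use this fact twice, always with $h \in \m_d \setminus I_\zeta$.\par
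\medskip
Take first as $\zeta$ the tangent direction $\gamma_\phi'(0)$ at $[e_0]$, and let $\nu \in T_xC$. Then $h\cdot(\partial_\nu F_i)(q_{x,w})$ lies in $\m^2 \subset I_\zeta$. The map
$$T \longrightarrow T_xC, \qquad w \longmapsto \partial_t\,q_{x,w}(\gamma_\phi(t))|_{t=0}$$
is the restriction of an affine linear map on $\W$, whose linear part kills $\kb^{\,n+1}\otimes(I_\zeta)_d$ and sends $\nu\otimes h$ to a non-zero multiple of $\nu$. So it is a submersion, and its value at a general $w \in T$ is not in $L$.\par
\medskip
Next fix $[t_0:t_1] \in \proj^1$ and set $z=\gamma_\phi(t_0,t_1)$. If $[z]=[e_0]$, then $q_{x,w}(z)$ is a non-zero multiple of $x$, so it is not in $\widehat Z$. Otherwise take $\zeta=\{[e_0],[z]\}$. Evaluating (\ref{star}) at $z$ we see that, for $w \in T$, the Jacobian matrix of $F$ has rank $r$ at $y=q_{x,w}(z) \in C$. For $\nu \in T_yC$ the forms $h\cdot(\partial_\nu F_i)(q_{x,w})$ vanish on $\zeta$. It follows that $w \mapsto q_{x,w}(z)$ is a smooth morphism from $T$ to a smooth open subset of $C$ of dimension $n+1-r$, and the inverse image of $\widehat Z$ has codimension at least two in $T$.\\
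Letting $[t_0:t_1]$ vary, we conclude that the $w \in T$ for which $(x,w)$ is not admissible form a subset of dimension less than $\dim T$. So a general $w \in T$ has both the required properties.
\end{proof}

\section{Arbitrary complete intersections - Sprays}

It remains to extend the local sprays $s_w$ and to compose them. We follow the localization argument of \cite[3.5.B]{Gr} and the composition of rank one sprays of \cite{KZ1}, which on the cone can be written down explicitly over $\kk$.

\begin{proof}[Proof of Theorem $(\ref{main})$]
Call {\em homogeneous spray of weight $\ell>0$} a $\kk$-morphism $S \colon C^\circ \times \A^1 \to C^\circ$ such that $S(y,0)=y$ and $S(\lambda y,\lambda^{-\ell}t)=\lambda S(y,t)$ for $\lambda \neq 0$.\par
\medskip
Let $x \in C^\circ(\kb)$, scaled so that one of its coordinates, say $x_0$, equals $1$. Let $w \in \W(\kk)$ be such that $(x,w)$ is admissible. Choose a form $H$ over $\kk$, divisible by $y_0$, such that $H(x) \neq 0$ and $(y/y_0,w)$ is admissible for every $y \in C$ with $H(y) \neq 0$. For these $y$ we can write
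$$s_w(y/y_0,t)=y/y_0+\sum_{k \ge 1}b_k(y)\,t^k,$$
where the sum is finite and the components of the $b_k$ are homogeneous fractions of degree zero, with powers of $H$ as denominators. For $M$ large enough
$$S(y,t)=y+y_0\sum_{k \ge 1}b_k(y)H(y)^{Mk}\,t^k$$
is a polynomial map, congruent to $y$ modulo $H$. For $y \in C^\circ$ its value is $y$ if $H(y)=0$, and it is $y_0\,s_w(y/y_0,H(y)^Mt)$ otherwise; in both cases it lies in $C^\circ$. As $C^\circ$ is reduced, $S$ is a homogeneous spray of weight $M\deg H$. Moreover $\partial_tS(x,0)$ is a non-zero multiple of the velocity of $(x,w)$.\par
\medskip
By Proposition (\ref{adm}) the vectors $\partial_tS(x,0)$ obtained in this way span $T_xC$. For a finite set of homogeneous sprays, the points at which these vectors span the tangent space form an open subset of $C^\circ$, stable under scaling. By quasi-compactness there are homogeneous sprays $S_1, \dots, S_p$, of weights $\ell_1, \dots, \ell_p$, for which this subset is $C^\circ$. The composition
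$$\mathbf S(y,t_1, \dots, t_p)=S_p(\dots S_2(S_1(y,t_1),t_2)\dots,t_p)$$
has derivative $\partial_tS_i(y,0)$ with respect to $t_i$ at the origin, so it is a dominating spray on the trivial bundle $C^\circ \times \A^p$.\\
Finally, $\mathbf S$ is equivariant for the action $\lambda\cdot(y,(t_i))=(\lambda y,(\lambda^{-\ell_i}t_i))$ of the multiplicative group. Therefore it descends to a dominating spray on the vector bundle $\bigoplus_i\Ol(-\ell_i)$ over $X \setminus Z$.
\end{proof}

\begin{question}
Each step in the proof of Theorem (\ref{solve}) increases the dimension of $U$ at least by the degree of the field of definition of a tooth, so the resulting $N$ is very large. Are smooth hypersurfaces elliptic in the whole range in which they are shown to be unirational in \cite{BR}?
\end{question}

\subsection{Other ambient spaces and real points}

We end by deducing the two corollaries stated in the introduction.

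\begin{proof}[Proof of Corollary $(\ref{complex})$]
(1) A linear space can be seen as a hyperplane, so assume that $X$ is not linear and that it spans $\proj^n$. Its codimension $c$ is then at most $d-1$. By \cite[Corollary 3]{BEL}, a smooth variety of degree $d \le n/2c$ is a complete intersection. So, if $\dim X$ is large, $X$ is a complete intersection of at most $d-1$ hypersurfaces of degree at most $d$, and Theorem (\ref{main}) applies.\par
\smallskip
(2) Let $\Delta \subset \mathrm{Hom}(\C^k,\C^n)$ be the cone of non-injective maps, which has codimension $n-k+1$. Its complement is the frame bundle of $\mathcal U$, on which the section becomes a collection of $r$ regular functions, $r$ being the rank of $\bigoplus_iS^{\lambda_i}\mathcal U^\ast$. These functions are homogeneous, of degrees $|\lambda_i|$, and extend across $\Delta$ to forms. Let $C$ be their zero scheme. By transversality their Jacobian matrix has rank $r$ on $C \setminus \Delta$. Hence, for $n$ large, the proof of Theorem (\ref{main}) gives a dominating spray $\mathbf S$ on a trivial bundle over $C \setminus \Delta$.\\
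The projection $\pi \colon C \setminus \Delta \to X$ is smooth and Zariski locally trivial. If $\iota$ is a local section of $\pi$, then $(x,t) \mapsto \pi(\mathbf S(\iota(x),t))$ is a dominating local spray, so $X$ is elliptic by Proposition (\ref{local}).\par
\smallskip
The last assertion follows from Proposition (\ref{acap}).
\end{proof}

\begin{proof}[Proof of Corollary $(\ref{real})$]
For $\kk=\R$ and $Z=\emptyset$ we have constructed a dominating spray, defined over $\R$, on the bundle $\bigoplus_i\Ol_X(-\ell_i)$, which is a subbundle of a trivial one. Taking real points we see that $X(\R)$ is malleable, and we conclude by Proposition (\ref{mall}).
\end{proof}

\begin{example}
The Fermat sphere $\{x_0^{2k}+\dots+x_n^{2k}=1\} \subset \R^{n+1}$ is the real locus of a smooth projective hypersurface, and it is diffeomorphic to the $n$-sphere. A $\mathcal C^\infty$ map to it from a nonsingular real algebraic variety of dimension less than $n$ is homotopic to a constant. So, if $n$ is large enough in terms of $k$, every such map is a limit of regular maps.
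\end{example}

\end{document}
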